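\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\usepackage[margin=28mm]{geometry}
\usepackage{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\newtheorem{conjecture}[thm]{Conjecture}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb C}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\PP}{\mathbb P}
\newcommand{\sA}{\mathcal A}
\newcommand{\sC}{\mathcal C}
\newcommand{\sE}{\mathcal E}
\newcommand{\sN}{\mathcal N}
\newcommand{\sO}{\mathcal O}
\newcommand{\bv}{\mathbf v}
\DeclareMathOperator{\Ku}{Ku}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\RHom}{RHom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\ext}{ext}
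\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fix}{Fix}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\ch}{ch}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\pr}{pr}

\title[Calabi--Yau fibres of Abel--Jacobi maps]{Calabi--Yau fibres of Abel--Jacobi maps of Gushel--Mukai threefolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the Kodaira dimension of every moduli space of stable objects of primitive class in the Kuznetsov component of a general Gushel--Mukai threefold. In dimension at least $14$ the Abel--Jacobi map is surjective with connected fibres. In dimension at least $18$ its general fibre is a Calabi--Yau manifold with full special unitary holonomy. The proofs use a Chern class formula involving the graph of the Serre involution, and rigid subvarieties made of iterated extensions.
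\end{abstract}
\maketitle

\section{Introduction}

Moduli spaces of stable bundles of coprime rank and degree on a curve fibre over the Jacobian, with Fano fibres. For a Fano threefold one can replace bundles by stable objects of the Kuznetsov component \cite{BLMS}, and the determinant by the Abel--Jacobi map to the intermediate Jacobian. Li, Lin, Pertusi and Zhao \cite{LLPZ} showed that the picture persists for cubic threefolds: in dimension greater than $5$ the Abel--Jacobi map is surjective, its fibres are connected, and the general one is Fano.

The Kuznetsov component of a Gushel--Mukai (GM) threefold is of a different kind, since its Serre functor is like that of an Enriques surface. Perry, Pertusi and Zhao proved that its moduli spaces are non-empty, and asked for their Kodaira dimension and for a description of the map to the intermediate Jacobian \cite[\S1.4]{PPZ26}. Pertusi's survey \cite{Per26} asks for the Kodaira dimension of the general fibre. To our knowledge, the answers in the literature are confined to the spaces of dimension $2$ and $3$, which come from EPW sextics and EPW cubes \cite{Bea11,Riz25}. Here we answer these questions for all primitive classes on a general GM threefold.

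\subsection*{Summary of the results}
Let $X$ be a GM threefold and $(J,\theta)$ its intermediate Jacobian, a principally polarized abelian variety of dimension $10$. The numerical Grothendieck group of $\Ku(X)$ is $\Z^2$, and the Euler form is minus the standard scalar product. Fix a primitive class $v$, and suppose that $X$ is general, that is, in a dense Zariski open set depending on $v$. The moduli space $M(v)$ of stable objects is then smooth and projective, of dimension
\[ d=v^2+1\in\{2,3,6,11,14,18,26,27,30,\dots\}. \]
Let $\pi\colon M(v)\to J$ be the Abel--Jacobi map.

\begin{thm}\label{thm:A}
The space $M(v)$ is irreducible, $K_{M(v)}\equiv2\pi^*\theta$, and
\[
\kappa(M(v))=\dim\pi(M(v))=\begin{cases} d&\text{if } d\le 6,\\ 9&\text{if } d=11,\\ 10&\text{if } d\ge14.\end{cases}
\]
The components of a general non-empty fibre of $\pi$ have Kodaira dimension $0$. If $d\geq14$, all fibres of $\pi$ are connected.
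\end{thm}

Thus the Abel--Jacobi map has maximal rank with exactly one exception: in dimension $11$ its image is a divisor. Our second result identifies the Beauville--Bogomolov type of the fibres.

\begin{thm}\label{thm:B}
Suppose $d\ge18$. Then $\pi$ is the Albanese map of $M(v)$, and its general fibre is a projective manifold of dimension $d-10$ with trivial canonical bundle and holonomy $\SU(d-10)$. The fundamental group of this fibre is finite, and it is trivial if $d$ is even.
\end{thm}

We obtain an infinite series of strict Calabi--Yau manifolds, of dimensions $8$, $16$, $17$, $20$, $25$, and so on. They can be compared with those obtained from Enriques surfaces by Oguiso--Schr\"oer \cite{OS11} and Sacc\`a \cite{Sac19}.

There are two main tools. The first refines the Chern class formula for the diagonal due to Ellingsrud--Str\o mme, Beauville and Markman \cite{ES93,Bea95,Mar02}. In our setting the Chern class equals $[\Delta]+(-1)^d[\Gamma]$, where $\Gamma$ is the graph of the involution given by the Serre functor. It controls only one eigenspace in cohomology, but this is enough to show that the general fibre of $\pi$ is never a curve (Proposition \ref{prop:nocurves}). The second tool is the extension of stable objects whose classes span a small lattice triangle, which we take from \cite{LLPZ}. By iterating it we map a tower of projective bundles to the general fibre. We prove that the tower lies in a single Beauville--Bogomolov factor and cannot move along the others, so that there are no others.

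Along the way we need $M(v)$ to be connected. For odd $d$ we prove this with the degeneration method of Flapan, Macr\`i, O'Grady and Sacc\`a \cite{FMOS}, which Rizzo \cite{Riz25} applied to the case $d=3$.

\subsection*{Remarks and further problems}

\begin{remark}[Other cases]
We do not treat non-primitive classes, or special threefolds for which $M(v)$ is singular. The questions above were also posed for quartic double solids. Section \ref{sec:diagonal} applies to them whenever the Serre involution acts freely on the moduli space, so in that case the fibres again have Kodaira dimension $0$. Our inductive arguments would pass through singular moduli spaces, and we do not carry them out there.
\end{remark}

We do not determine the holonomy of the fibres for $d=11$ and $d=14$. We expect the following.

\begin{conjecture}
For $d=11$ the image of $\pi$ is a theta divisor and the general fibre is a K3 surface. For $d=14$ the general fibre has holonomy $\SU(4)$.
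\end{conjecture}

\subsection*{Structure of the paper}
Section \ref{sec:prelim} collects known results. Section \ref{sec:diagonal} computes the canonical class and proves the formula for $[\Delta]\pm[\Gamma]$, and Section \ref{sec:fixed} treats connectedness for odd $d$. We study the image of $\pi$ in Section \ref{sec:image} and the holonomy of its fibres in Section \ref{sec:holonomy}, which ends with the proofs of the two theorems.

\subsection*{Conventions}
The base field is $\C$. Cohomology has rational coefficients, extended to $\R$ or $\C$ when needed, unless $\Z$ is indicated. Projective bundles parametrize lines. Superscripts $(1)$ and $(2)$ denote pullbacks from the factors of a product.

\section{Stable objects on Gushel--Mukai threefolds}\label{sec:prelim}

\subsection{Moduli spaces}
A general GM threefold $X$ is a quadric section of the smooth fourfold $\Gr(2,5)\cap\PP^7$. The Serre functor of $\Ku(X)$ is $\tau[2]$, where $\tau$ is an involution acting trivially on $K_{\rm num}(\Ku(X))=\Z^2$, and $\chi(v,w)=-v\cdot w$ \cite{KP18}. We use the stability condition of \cite{BLMS}. It is fixed by $\tau$, and its central charge identifies $\R^2$ with $\C$ \cite{PR23,PPZ26}. The equivariant category of $\Ku(X)$ is the Kuznetsov component of a GM fourfold $X'$.

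\begin{thm}[{\cite[Theorems 1.3, 1.6, 1.7]{PPZ26}, \cite{PPZ22}}]\label{thm:PPZ}
Let $v$ be primitive and $d=v^2+1$.
\begin{enumerate}[(i)]
\item For general $X$, the space $M(v)$ is non-empty, smooth and projective of pure dimension $d$, and $\tau$ acts freely on it.
\item For very general $X$, the quotient $N(v)=M(v)/\tau$ is the fixed locus of an antisymplectic involution of a moduli space of objects of $\Ku(X')$. The latter is a hyperk\"ahler manifold of $K3^{[d]}$-type. Its invariant lattice is generated by an ample class $\lambda$ of square $2(d-1)$ and divisibility $d-1$, which corresponds under the Mukai isomorphism to a generator of $v^\perp\subset\Z^2$.
\end{enumerate}
\end{thm}

In particular, the determinant line bundle on $M(v)$ attached to a non-zero class in $v^\perp$ is ample or anti-ample. As $\chi$ is unimodular, $M(v)$ has a universal family $\sE$. As $X$ varies in a suitable Zariski open set, the $M(v)$ form a smooth projective family \cite{BLMNPS,PPZ26}.

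\emph{Until Section \ref{ssec:main}, the threefold $X$ is very general.}

\subsection{The intermediate Jacobian}
Choose a linear section $s$ of $K_0(\Ku(X))\to\Z^2$. For $E$ of class $v$, let $\pi(E)\in J$ be the Abel--Jacobi invariant of $c_2([E]-s(v))$. Then $\pi$ is additive on exact triangles. We write
\[ I(v)=\pi(M(v)),\qquad e(v)=\dim I(v). \]
The odd topological $K$-group of $\Ku(X)$ is rationally $H^3(X)$. The involution $\tau$ acts on it by $-1$, because $1+\tau$ factors through $\Ku(X')$ and $X'$ has no odd cohomology.

\begin{lemma}\label{lem:monodromy}
The Hodge group of $J$ is $\Sp_{20}$. In particular, $J$ is simple and its Hodge classes are polynomials in $\theta$. Every monodromy invariant subgroup of $H_3(X,\Z)$ has the form $mH_3(X,\Z)$.
\end{lemma}
\begin{proof}
The fourfold $\Gr(2,5)\cap\PP^7$ has no odd homology. Hence the vanishing cycles generate $H_3(X,\Z)$; up to sign they form one orbit. The monodromy is Zariski dense in $\Sp_{20}$ \cite[\S4.4]{Del80}, and the first claim follows because $X$ is very general. If $\Lambda$ is an invariant subgroup, the ideal $\Lambda\cdot\eta=m\Z$ does not depend on the vanishing cycle $\eta$. The Picard--Lefschetz formula gives $m\eta\in\Lambda$, and unimodularity gives $\Lambda\subset mH_3(X,\Z)$.
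\end{proof}

We use two results of Debarre on simple abelian varieties.

\begin{thm}[\cite{Deb95}]\label{thm:debarre}
Let $f_i\colon V_i\to J$, $i=1,2$, be morphisms from irreducible smooth projective varieties, with images of dimension $e_i$. The image of $f_1+f_2\colon V_1\times V_2\to J$ has dimension $\min(10,e_1+e_2)$. If $e_1+e_2>10$ and one of the $f_i$ is surjective on $H_1(-,\Z)$, the fibres of $f_1+f_2$ are connected.
\end{thm}

\subsection{Extensions}\label{ssec:ext}
Let $v=v_-+v_+$, with $v_\pm$ primitive and not proportional. We choose the labels and the phases so that $\phi(v_-)<\phi(v_+)<\phi(v_-)+1$. For $E_\pm\in M(v_\pm)$, Serre duality shows that $\Ext^i(E_+,E_-)=0$ unless $i=1,2$. Thus
\[ \ext^1(E_+,E_-)-\ext^2(E_+,E_-)=v_-\cdot v_+ . \]

\begin{lemma}[{see \cite[\S2]{LLPZ}}]\label{lem:triangle}
Let $E_-\to E\to E_+$ be a non-split extension. The vertices of the Harder--Narasimhan polygon of $E$ are lattice points of the triangle $(0,v_+,v)$ other than $v_+$. In particular, $E$ is stable if $v_-,v_+$ is a basis of $\Z^2$.
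\end{lemma}
\begin{proof}
The factors of $E$ have phases in $[\phi(v_-),\phi(v_+)]$, so the polygon lies in the triangle. If $v_+$ were a vertex, the first factor would be stable of class $v_+$. It would map isomorphically to $E_+$ and split the extension.
\end{proof}

The resulting list of possible classes of factors is unchanged if the roles of $v_-$ and $v_+$ are exchanged. So we may name classes up to an isometry of $\Z^2$, and write a primitive class with $v^2\ge5$ as $(a,b)$ with $a>b>0$. It is the sum of its two Farey \emph{parents} $v_\pm$, which form a basis of $\Z^2$ and lie in the cone spanned by $(1,0)$ and $(1,1)$. We have $v_-\cdot v_+\ge1$, with equality only for $v=(2,1)$. A rational section of the sheaf of extensions then defines a rational map
\begin{equation}\label{eq:ext}
M(v_-)\times M(v_+)\dashrightarrow M(v)
\end{equation}
lying over the addition of $J$. In particular $I(v_-)+I(v_+)\subset I(v)$.

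\section{The diagonal and the Serre involution}\label{sec:diagonal}

In this section $\sC$ is one of two categories. The first is $\Ku(X)$. The second is $\sC_S=D^b([S/\iota])$, where $S$ is a K3 double plane with involution $\iota$ and ramification curve $C$, of genus $10$. The Serre functor of $\sC_S$ is $\tau[2]$, where $\tau$ is the twist by the sign character, and $\sC_S$ has a semiorthogonal decomposition into $D^b(\PP^2)$ and $D^b(C)$ \cite{IU15}. For $\sC_S$ we let $(J,\theta)$ be the Jacobian of $C$, and we let $\pi(E)$ be the determinant of the component of $E$ in $D^b(C)$, up to a fixed translation.

In both cases the topological $K$-groups $K^0(\sC)$ and $K^1(\sC)$ are free, with unimodular Euler form, and $K^0(\sC)_\Q$ is spanned by classes of objects. Let $(e_i)$ be a homogeneous basis.

Let $\sE$ be a family of objects of class $w\in K^0(\sC)$ over a smooth projective $M$ of pure dimension $d$. We assume that its members are pairwise non-isomorphic and stable of one phase (for $\sC_S$, stable in $D^b(S)$), and that the Kodaira--Spencer map is an isomorphism. We also assume one of the following:
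\begin{enumerate}
\item[(A)] $\sC=\Ku(X)$ and $M=M(v)$, so that $\tau$ acts freely on $M$;
\item[(B)] $\sC=\sC_S$ and $\tau w\ne w$.
\end{enumerate}
Put $V=-[\RHom(\sE^{(1)},\sE^{(2)})]\in K^0(M\times M)$, a class of rank $d-1$. The K\"unneth theorem in $K$-theory gives
\begin{equation}\label{eq:kunneth}
[\sE]=\sum x_i\boxtimes e_i,\qquad V=\sum\pm\chi(e_i,e_j)\,x_i^\vee\boxtimes x_j ,\qquad x_i\in K^*(M).
\end{equation}

\subsection{The canonical class}

\begin{proposition}\label{prop:K}
In $H^2(M)$ we have $K_M=2\pi^*\theta+c_1(\RHom(w-\tau w,\sE))$. In case {\rm(A)}, $K_M=2\pi^*\theta$.
\end{proposition}
\begin{proof}
We have $K_M=c_1(\RHom(\sE,\sE))$. Put $u=\sum c_1(x_i)e_i$, the sum being over the even $e_i$. The even terms of \eqref{eq:kunneth} contribute $\chi(w,u)-\chi(u,w)=\chi(w-\tau w,u)$.

The odd terms are computed by Grothendieck--Riemann--Roch. For $\sC_S$ they give $-\int_C\gamma^2=2\pi^*\theta$, where $\gamma\in H^1(M)\otimes H^1(C)$ is the K\"unneth component of $\ch_1$ of the family induced on $C$. For $\Ku(X)$ they give $+\int_X\gamma^2$, where $\gamma\in H^1(M)\otimes H^3(X)$ is the component of $\ch_2(\sE)$. This is again $2\pi^*\theta$, because the Hodge--Riemann signs on $H^{2,1}(X)$ and $H^{1,0}(C)$ are opposite.
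\end{proof}

\subsection{The Chern class formula}

\begin{proposition}\label{prop:diagonal}
Let $\Delta\subset M\times M$ be the diagonal. Let $\Gamma$ be the graph of $\tau$ in case {\rm(A)}, and $\Gamma=\emptyset$ in case {\rm(B)}. Then
\[ c_d(V)=[\Delta]+(-1)^d[\Gamma]\quad\text{in } H^{2d}(M\times M,\Z). \]
\end{proposition}
\begin{proof}
By stability and Serre duality, $\RHom(\sE^{(1)},\sE^{(2)})$ is represented by a complex of vector bundles $B^0\xrightarrow{\alpha}B^1\xrightarrow{\beta}B^2$. Its fibrewise $H^0$ is a line on $\Delta$ and vanishes elsewhere. Its fibrewise $H^2$ is a line on $\Gamma$ and vanishes elsewhere. Choose Hermitian metrics. The images of $\alpha$ and of the adjoint $\beta^*$ are orthogonal, so the smooth bundle map
\[ (\alpha,\beta^*)\colon B^0\oplus B^2\to B^1 \]
has kernel $H^0\oplus H^2$ and cokernel $H^1$. It drops rank, by one, exactly on $\Delta\sqcup\Gamma$.

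At $(E,E)$, its derivative along the second factor is, up to sign, the Yoneda isomorphism
\[ \Ext^1(E,E)\to\Hom(\Hom(E,E),\Ext^1(E,E)). \]
At $(E,F)$ with $F=\tau E$, the derivative of $\beta$ is the Yoneda map
\[ \Ext^1(F,F)\to\Hom(\Ext^1(E,F),\Ext^2(E,F)), \]
which is an isomorphism by Serre duality. Hence the derivative of $\beta^*$ is an \emph{antilinear} isomorphism onto $\Hom(H^2,H^1)$. So $(\alpha,\beta^*)$ is transverse to the stratum of maps with one-dimensional kernel. The induced coorientation is the complex one on $\Delta$, and $(-1)^d$ times the complex one on $\Gamma$. We conclude by the Thom--Porteous formula.
\end{proof}

For $y\in H^*(M)$ we write $\Phi(y)=\pr_{1*}(c_d(V)\cdot y^{(2)})$.

\begin{corollary}\label{cor:B}
In case {\rm(B)}, $M$ is connected, $H^*(M,\Z)$ is torsion free, and $H^{p,0}(M)=\pi^*H^{p,0}(J)$ for all $p$.
\end{corollary}
\begin{proof}
We argue as in \cite{Mar07}. The $x_i$ classify a map from $M$ to a product $\mathbf B$ of copies of $BU$ and $U$. This space is connected and has torsion free cohomology. By \eqref{eq:kunneth}, $[\Delta]=\sum\alpha_j\times\beta_j$ with integral classes pulled back from $\mathbf B$. So every integral class $y$ equals $\sum(\int\beta_jy)\alpha_j$. This proves the first two claims.

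It also shows that the components of the $\ch(x_i)$ generate $H^*(M)$. They are K\"unneth components of algebraic classes, and so give generators of types $(k,k)$, $(k+1,k)$ and $(k,k+1)$. The only generators of type $(p,0)$ with $p>0$ lie in $\pi^*H^{1,0}(J)$.
\end{proof}

\subsection{Tautological classes on $M(v)$}\label{ssec:taut}
We now consider case (A). Let $\xi_0=v/|v|$ and $\xi_1$ be an orthonormal basis of $\R^2$. There is a unique $c\in H^2(M)$ such that
\begin{equation}\label{eq:normal}
\ch(\sE)e^{-c}=(|v|+p_4+p_6+\cdots)\ch(\xi_0)+(\ell+q_4+q_6+\cdots)\ch(\xi_1)+\gamma_1+\gamma_3+\cdots,
\end{equation}
with $\ell\in H^2(M)$, $p_i,q_i\in H^i(M)$ and $\gamma_i\in H^i(M)\otimes H^3(X)$. By Theorem \ref{thm:PPZ}, $\ell$ is a non-zero multiple of an ample class. The even classes have type $(k,k)$. The components of $\gamma_{2k+1}$ have types $(k+1,k)$ and $(k,k+1)$, and those of $\gamma_1$ span $\pi^*H^1(J)$. Let $R\subset H^*(M)$ be the ring generated by all these classes.

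Since $V$ has rank $d-1$, the class $c_d(V)$ does not change when $\ch(V)$ is multiplied by the exponential of a class of degree $2$. So we may compute it from \eqref{eq:normal}. It is the part of complex degree $d$ of $\exp\sum_{k\ge1}(-1)^{k-1}(k-1)!\ch_k$, where
\begin{equation}\label{eq:chV}
\begin{split}
\ch={}&(|v|+p_4-\cdots)^{(1)}(|v|+p_4+\cdots)^{(2)}+(-\ell+q_4-\cdots)^{(1)}(\ell+q_4+\cdots)^{(2)}\\
&+\sum_{i,j}\pm\wp_{ij},\qquad\qquad \wp_{ij}=\int_X\gamma_i^{(1)}\gamma_j^{(2)}.
\end{split}
\end{equation}
Here $\wp_{11}$ is the pullback of the Poincar\'e class $\wp\in H^1(J)\otimes H^1(J)$.

\begin{corollary}\label{cor:A}
The $(-1)^d$-eigenspace of $\tau^*$ on $H^*(M(v))$ is the part of $R$ in degrees congruent to $d$ modulo $2$. Consequently:
\begin{enumerate}[(i)]
\item if $d$ is even, $N(v)$ is connected;
\item if $N(v)$ is connected and $e(v)>0$, then $M(v)$ is connected;
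\item if $\pi$ is surjective, then $\chi(\omega_{M(v)})=2^{10}$.
\end{enumerate}
\end{corollary}
\begin{proof}
We have $\Phi=1+(-1)^d\tau^*$, and the image of $\Phi$ lies in $R$. The pullback of $\sE$ by the involution of $M$ is $\tau(\sE)$ up to a line bundle. Since $\tau$ acts by $1$ on $K^0(\sC)$ and by $-1$ on $H^3(X)$, the normalization \eqref{eq:normal} shows that $\tau^*$ acts on $R$ by $(-1)^{\deg}$. This proves the first claim and (i).

If $N(v)$ is connected and $M(v)$ is not, both eigenspaces are isomorphic to $H^*(N(v))$. Then $d$ is even and $H^1(M(v))=0$, so $e(v)=0$. This proves (ii).

If $\pi$ is surjective, the $(-1)^d$-eigenspace in $H^p(\sO_M)$ is $H^p(\sO_J)$ for $p\equiv d$, and is zero otherwise. Its Euler characteristic is $(-1)^d2^9$. The other eigenspace has the same Euler characteristic, because $\tau$ acts freely.
\end{proof}

\section{Fixed loci of odd dimension}\label{sec:fixed}

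Corollary \ref{cor:A} does not give the connectedness of $N(v)$ for odd $d$. We deduce it from the following statement, which concerns the polarizations singled out in \cite[\S1.4]{FMOS}.

\begin{proposition}\label{prop:fixed}
Let $n\ge11$ be odd. Let $Y$ be a manifold of $K3^{[n]}$-type with an antisymplectic involution whose invariant lattice is generated by an ample class $\lambda$ of square $2(n-1)$ and divisibility $n-1$. Then the fixed locus has at most one connected component.
\end{proposition}

\subsection{A degeneration}
Embed $H^2(Y,\Z)$ in the Mukai lattice following Markman, as the orthogonal of a vector $\bv$ of square $2(n-1)$. Let $T$ be the saturation of $\Z\bv+\Z\lambda$. The isometry class of $(T,\lambda)$ determines the deformation class of $(Y,\lambda)$ \cite{Apo14}, and hence that of the fixed locus. The index of $\Z\bv+\Z\lambda$ in $T$ is the divisibility of $\lambda$. So $T$ is even and positive definite of discriminant $4$, that is, $T\simeq\langle2\rangle^{\oplus2}$. In suitable coordinates $\bv=(a,b)$ and $\lambda=\pm(-b,a)$, with $a,b$ positive and coprime and $a^2+b^2=n-1$. As $n$ is odd, $a$ and $b$ are odd.

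Let $S$ be a double plane with $\Pic S=\Z h$. We realize these data by the Mukai vectors
\[ \bv=(a,bh,-a),\qquad \lambda=\pm(-b,ah,b), \]
which are orthogonal to $\delta=v(\sO_S)=(1,0,1)$. For $\operatorname{Im}z>1$ consider the geometric stability condition with central charge $Z=(e^{zh},-)$ \cite{Bri08}. It is $\iota$-invariant, and $\sO_S$ is stable for it \cite[Corollary 3.11]{BMS16}. The function
\[ \frac{Z(\delta)}{Z(\bv)}=-\frac{1+z^2}{a+2bz-az^2} \]
has a simple zero at $z=i$. It is real and positive along an arc leaving $i$ in the direction $-b+ai$. Choose $\sigma_0$ on this arc with $\sqrt n\,|Z(\delta)|<|Z(\bv)|$. Let $\sigma$ be a nearby generic condition for which $\sO_S$ has smaller phase than $\bv$, and put $Y_0=M_\sigma(\bv)$.

\begin{lemma}\label{lem:JH}
Every $E\in Y_0$ is an extension $\sO_S^{\oplus j}\to E\to F$, where $j=\hom(\sO_S,E)$ and $F$ is $\sigma_0$-stable. For given $F$, these objects are parametrized by $\Gr(j,\Ext^1(F,\sO_S))=\Gr(j,2j)$.
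\end{lemma}
\begin{proof}
Since $\gcd(2a,b)=1$, the lattice $\Z\bv+\Z\delta$ is saturated. So a $\sigma_0$-stable factor of $E$ has class $x\bv+y\delta$ with $x,y\in\Z$. It satisfies $y^2\le(n-1)x^2+1$ and $x|Z(\bv)|+y|Z(\delta)|>0$. Hence $x\ge0$, and $x=0$ forces the factor to be $\sO_S$. Thus exactly one factor differs from $\sO_S$. A $\sigma_0$-semistable $E$ is therefore $\sigma$-stable if and only if $\Hom(E,\sO_S)=0$. The lemma follows, because $\sO_S$ is rigid and $(\bv-j\delta,\delta)=2j$.
\end{proof}

By \cite[Theorem 1.4]{BM14a} and \cite[Theorem 5.7]{BM14b}, $\lambda$ defines a divisorial contraction $\varphi\colon Y_0\to\bar Y$ whose fibres are these Grassmannians. The stratum indexed by $j$ has codimension $j^2$. The exceptional locus $D=\{j\geq 1\}$ is the zero locus of a determinant, so it is an irreducible divisor, generically a $\PP^1$-bundle. The involution $\iota$ acts on $Y_0$ and $\bar Y$, and the invariant part of $H^2(Y_0)$ is spanned by $\lambda$ and $[D]$.

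In this situation \cite[Proposition 2.1 and Corollary 2.2]{FMOS} provide a flat family $\mathcal Y$ over a disc, with a fibrewise involution and central fibre $(\bar Y,\iota)$. The other fibres are smooth deformations of $Y_0$ on which $\lambda$ is ample and spans the invariant part of $H^2$. It suffices to prove Proposition \ref{prop:fixed} for them.

\subsection{The components in the central fibre}
A fixed object $E\in Y_0$ has two linearizations, exchanged by $\tau$. Write $\sO$ for $\sO_S$ with its natural linearization, and put $\epsilon=[\sO]-[\tau\sO]$. If $E\notin D$, then $\RHom_S(\sO_S,E)=0$, so the class $w$ of a linearization satisfies
\begin{equation}\label{eq:orth}
\chi(\sO,w)=\chi(\tau\sO,w)=0 .
\end{equation}
The $\tau$-anti-invariant part of $K^0(\sC_S)_\Q$ is $H^{\rm even}(C)$, by the localization theorem. On this plane $\chi$ is skew and non-degenerate. Hence \eqref{eq:orth} gives $w-\tau w=k\epsilon$. Taking the trace of $\iota$ at a point of $C$ shows that $k$ is an integer congruent to the rank $a$ modulo $2$, so $k$ is odd. The class $w+\tau w$ depends only on $\bv$. Thus $w=w_k$ is determined by $k$, and
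\[ \tau w_k=w_{-k},\qquad w_{k-2}=w_k-\epsilon. \]

For odd $k>0$, let $N_k\subset\Fix(\iota)$ be the open and closed locus of objects with a linearization of class $w_k$. It is smooth and Lagrangian. The space $Y_0$ is a fine moduli space because $\gcd(a,2b)=1$. The double cover of $N_k$ given by linearizations is trivial because $w_k\ne w_{-k}$. So $N_k$ carries a family $\sE$ as in case (B), and is connected or empty by Corollary \ref{cor:B}.

\begin{lemma}\label{lem:chain}
No non-empty $N_k$ is contained in $D$. If $k\ge3$ and $N_k\ne\emptyset$, there is a fibre $P\simeq\PP^1$ of $\varphi$ on which $\iota$ has two fixed points, one in $N_k$ and one in $N_{k-2}$.
\end{lemma}
\begin{proof}
Let $E\in N_k$ lie in the stratum $j$, and let $j_\pm$ be the dimensions of the eigenspaces of $\Hom(\sO_S,E)$. The quotient $F$ inherits a linearization. By \eqref{eq:orth} and Serre duality, $\chi(F,\sO)=\chi(F,\tau\sO)=-j$. So both eigenspaces of $\Ext^1(F,\sO_S)$ have dimension $j$, and for given $F$ the object $E$ moves in a family of dimension $2j_+j_-\le j^2/2$. The object $F$ moves in the fixed locus of an antisymplectic involution, of dimension $n-j^2$. Hence the stratum $j$ has codimension at least $j^2/2$ in $N_k$. This proves the first claim, and shows that a divisor of $N_k$ contained in $D$ has $j=1$ at its general point.

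The complexes $\RHom(\sO,\sE)$ and $\RHom(\tau\sO,\sE)$ lie in degrees $0,1$ and are generically acyclic. Their determinants define effective divisors $D^+$ and $D^-$ on $N_k$. Proposition \ref{prop:K} gives
\[ K_{N_k}\equiv2\pi^*\theta+k(D^--D^+). \]
Suppose $D^+=0$. By Corollary \ref{cor:B}, every numerically trivial line bundle on $N_k$ comes from $J$. So $K_{N_k}-kD^-$ is the pullback of a line bundle of class $2\theta$, which is globally generated. Then $H^{n,0}(N_k)\ne0$. This contradicts Corollary \ref{cor:B}, as $n>10$.

Therefore $D^+\neq0$, and some $E\in N_k$ is an extension $\sO\to E\to F$ with $j=1$. The other fixed point of the fibre through $E$ is an extension $\tau\sO\to E'\to F$, of class $w_k-\epsilon$.
\end{proof}

\begin{lemma}\label{lem:tangent}
For $P$ as in Lemma \ref{lem:chain}, the $\iota$-invariant part of the Zariski tangent space of $\bar Y$ at $\varphi(P)$ has dimension at most $n+1$.
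\end{lemma}
\begin{proof}
The family over $P$ is an extension of $F\boxtimes\sO_P$ by $\sO_S\boxtimes\sO_P(1)$. This filters $T_{Y_0}|_P$, with graded pieces $\sO_P(2)$, $\Ext^1(F,F)\otimes\sO_P$ and $\sO_P(-2)$. So the conormal bundle $\sN^\vee$ of $P$ is $\sO_P(2)\oplus\sO_P^{2n-2}$. Its symmetric powers have no $H^1$, and their sections are generated in degree one. By the theorem on formal functions, the cotangent space of $\bar Y$ at $\varphi(P)$ is $H^0(\sN^\vee)$. The invariant part of $\Ext^1(F,F)$ has dimension $n-1$. That of $H^0(\sO_P(2))$ has dimension at most $2$, since $\iota$ acts non-trivially on $P$.
\end{proof}

\subsection{Proof of Proposition \ref{prop:fixed}}
After a finite base change, each connected component of the fixed locus of a smooth fibre sweeps out an irreducible subvariety $\mathcal Z_\alpha\subset\mathcal Y$ of dimension $n+1$. These are disjoint outside the central fibre. The central fibre of $\mathcal Z_\alpha$ is non-empty, of pure dimension $n$, and fixed by $\iota$. The fixed locus in $\varphi(D)$ has dimension less than $n$. So this central fibre is a union of some of the $\varphi(N_k)$.

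At a general point of $\varphi(N_k)$ the family $\mathcal Y$ is smooth over the disc, and so is its fixed locus. Hence each non-empty $\varphi(N_k)$ lies in exactly one $\mathcal Z_\alpha$.

Suppose $\varphi(N_k)\subset\mathcal Z_\alpha$ and $\varphi(N_{k-2})\subset\mathcal Z_\beta$ with $\alpha\ne\beta$. Both contain the point $\varphi(P)$ of Lemma \ref{lem:chain}. By Lemma \ref{lem:tangent}, near this point the fixed locus of $\mathcal Y$ embeds in a manifold of dimension $n+2$. So $\mathcal Z_\alpha\cap\mathcal Z_\beta$ has dimension at least $n$, and contains some non-empty $\varphi(N_l)$. This is impossible. By descending induction on $k$, every $\mathcal Z_\alpha$ contains $\varphi(N_1)\neq\emptyset$, so there is at most one of them.\qed

\section{The image of the Abel--Jacobi map}\label{sec:image}

\subsection{Small classes and irreducibility}

\begin{proposition}\label{prop:irreducible}
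For every primitive $v$, the space $M(v)$ is irreducible. If $d\le3$, then $e(v)=d$. If $d\ne3$, then $H_1(M(v),\Z)\to H_1(J,\Z)$ is surjective.
\end{proposition}
\begin{proof}
The quotient $N(v)$ is connected: by Corollary \ref{cor:A} for even $d$, by Proposition \ref{prop:fixed} for odd $d\ge11$, and by \cite[Theorem 1.2]{Riz25} for $d=3$, where it deforms to the fixed locus of an EPW cube. For $d=2$ we have $K_{N(v)}^2=360$ by \cite[Theorem 2]{Bea11}, applied with trace $-19$ on $H^{1,1}$. For $d=3$ we have $K_{N(v)}^3>0$ by \cite[Theorem 1.1]{Riz25}. In both cases $e(v)=d$ by Proposition \ref{prop:K}. By \eqref{eq:ext} and induction, $e(v)>0$ for all $v$. So $M(v)$ is connected by Corollary \ref{cor:A}.

Let $d=2$. The image of $H_1(M(v),\Z)$ is monodromy invariant, so it equals $mH_1(J,\Z)$ by Lemma \ref{lem:monodromy}. Then $\pi$ factors through multiplication by $m$, and $m^4$ divides $(\pi^*\theta)^2=K_{M(v)}^2/4=180$. Hence $m=1$. A class with $d\ge6$ has a parent with $d\ne3$, so the last claim follows by induction from \eqref{eq:ext}.
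\end{proof}

\subsection{The fibres are not curves}

\begin{proposition}\label{prop:nocurves}
For every primitive $v$ we have $e(v)\ne d-1$.
\end{proposition}
\begin{proof}
Suppose $e=e(v)=d-1$. Then $\pi_*1=0$. The Hodge group is $\Sp_{20}$, and $H^1(J)$ occurs once in each odd exterior power. Therefore
\[ \pi_*\ell=\nu\,\theta^{10-e},\qquad \pi_*\gamma_3=\mu\,\theta^{10-e}\gamma_1 \]
for some numbers $\mu,\nu$, where we view $\gamma_1$ as a class on $J\times X$. As $\pm\ell$ is ample, $\nu\ne0$.

Choose bases $a_i$ of $H^{1,0}(J)$ and $b_i$ of $H^{0,1}(J)$ with $\theta=\sum a_ib_i$. Then $\wp=\sum(a_i^{(1)}b_i^{(2)}-b_i^{(1)}a_i^{(2)})$. Choose a set $L$ of $e$ indices such that $a_L=\prod_{i\in L}a_i$ has non-zero pullback to $M$. Using \eqref{eq:chV}, expand $c_d(V)$ as a sum of terms $y^{(1)}y'^{(2)}$, where $y,y'$ are monomials in the generators of $R$.

\smallskip\noindent\emph{Step 1: $\mu=0$.} Since $d+e$ is odd, $\Phi(\pi^*a_L)=0$. Only terms with $y$ of type $(e,0)$ contribute to this class, and such a $y$ is a product of $e$ components of $\gamma_1$. These terms are products of $e$ factors $\wp_{1j}$ and of factors $p_i^{(2)}$. The total complex degree is $e+1$, and each $p_i$ has complex degree at least $2$. So they come from $\pm\wp_{11}^{e-1}\wp_{13}/(e-1)!$. Pushing the second factor forward to $J$, we get
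\[ 0=\mu\,\pi^*\pr_{1*}\big(\wp^e\cdot(\theta^{10-e}a_L)^{(2)}\big). \]
The class $\pr_{1*}(\cdots)$ is a non-zero multiple of $a_L$. Hence $\mu=0$.

\smallskip\noindent\emph{Step 2: $\nu=0$.} Fix $i\in L$, and put $z=a_Lb_i$ and $z'=b_La_i$. The class $z$ has degree $d$, so $\Phi(\pi^*z)=2\pi^*z$. Therefore
\[ \int_{M\times M}c_d(V)\,(\pi^*z')^{(1)}(\pi^*z)^{(2)}=2\int_M\pi^*(z'z)=0 . \]
Only terms with $y$ of type $(e,1)$ contribute on the left. Apart from factors $\pi^*a_j$, such a monomial contains a single generator: some $\pi^*b_j$, a component of $\gamma_3$, or $\ell$. In the first two cases $\int_My\,\pi^*z'=0$, because $\pi_*1=0$ and $\mu=0$. For degree reasons, terms of the third kind come from $\pm\wp_{11}^{e-1}\ell^{(1)}\ell^{(2)}/(e-1)!$. Thus
\[ 0=\nu^2\int_{J\times J}\wp^{e-1}(\theta^{10-e}z')^{(1)}(\theta^{10-e}z)^{(2)}. \]
Exactly one monomial of $\wp^{e-1}$ contributes, namely $a_{L\setminus i}^{(1)}b_{L\setminus i}^{(2)}$, and its contribution is non-zero. So $\nu=0$, a contradiction.
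\end{proof}

\begin{corollary}\label{cor:six}
If $d=6$, then $e(v)=6$.
\end{corollary}
\begin{proof}
The image $I(2,1)$ contains $I(1,0)+I(1,1)$, which has dimension $5$ by Theorem \ref{thm:debarre}.
\end{proof}

\subsection{Dimension eleven}

\begin{proposition}\label{prop:eleven}
If $d=11$, then $e(v)=9$.
\end{proposition}
\begin{proof}
Proposition \ref{prop:nocurves} gives $e(v)\le9$. For the other inequality, write $v=(3,1)$ as the sum of the orthogonal classes $\{v_-,v_+\}=\{(2,-1),(1,2)\}$. Let
\[ \Sigma=\{(E_+,E_-)\mid\Ext^1(E_+,E_-)\ne0\}\subset M(v_+)\times M(v_-), \]
and let $\Sigma'\subset J$ be its image under $\pi+\pi$.

By Lemma \ref{lem:triangle}, an unstable non-split extension has Harder--Narasimhan factors of classes $\{(2,1),(1,0)\}$ or $\{(1,1),(2,0)\}$. The invariants of semistable objects of class $(2,0)$ form a set of dimension at most $5$. Indeed, the strictly semistable ones map to $I(1,0)+I(1,0)$. The stable ones with $\tau E\not\simeq E$ have $\ext^1(E,E)=5$. On families with $\tau E\simeq E$ the map $\pi$ is locally constant, since $\tau=-1$ on $H^3(X)$. So the invariants of unstable extensions lie in a set of dimension at most $8$, and the rest of $\Sigma'$ lies in $I(v)$. It remains to prove that $\dim\Sigma'\ge9$.

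Suppose not. Then $\Sigma$ is not the whole product, by Theorem \ref{thm:debarre}. As $v_-\cdot v_+=0$, it is the support of a determinantal divisor, possibly empty. The $H^1\otimes H^1$ component of the class of this divisor is the pullback of $\pm\wp$. Let $\theta_1,\theta_2,\theta_+$ be the pullbacks of $\theta$ to $J\times J$ by the projections and by the addition. By Corollary \ref{cor:six} and Lemma \ref{lem:monodromy}, the divisor pushes forward to $\alpha\theta_1^4\theta_2^4$, where $\alpha$ is a linear combination of $\theta_1,\theta_2,\wp$ in which $\wp$ occurs. Our assumption gives
\begin{equation}\label{eq:vanish}
\alpha\,\theta_1^4\theta_2^4\theta_+^9=0 .
\end{equation}
Use the first projection and the addition as coordinates on $J\times J$, and let $\wp'=\theta_1+\theta_+-\theta_2$ be the corresponding Poincar\'e class. Then
\[ \theta_+^{11}=\wp'\theta_+^{10}=0,\qquad \wp'^2\theta_+^9=-\tfrac15\theta_1\theta_+^{10},\qquad\theta_1^{10}\theta_+^{10}\ne0 . \]
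Write $\alpha=t_1\theta_1+t_2\wp'+t_3\theta_+$. Multiplying \eqref{eq:vanish} by $\theta_1\theta_+$, by $\theta_1\wp'$ and by $\theta_1^2$ gives successively $t_1=0$, $t_2=0$ and $t_3=0$. This contradicts $\alpha\ne0$.
\end{proof}

\subsection{Surjectivity and connected fibres}

\begin{proposition}\label{prop:surjective}
If $d\ge14$, then $\pi\colon M(v)\to J$ is surjective with connected fibres.
\end{proposition}
\begin{proof}
We use induction on $d$. We first find a rational map \eqref{eq:ext} with $e(v_-)+e(v_+)\ge11$. If $d\ge18$, one parent of $v$ has square at least $10$, so the parents will do.

If $d=14$, write $v=(3,2)=(3,1)+(0,1)$. The scalar product of the summands is $1$, so every pair has non-split extensions. By Lemma \ref{lem:triangle}, the unstable ones have factors of classes $(1,1)$ and $(2,1)$, so their invariants lie in a set of dimension $9$. As $I(3,1)+I(0,1)=J$, the extensions of a general pair are stable. This gives the rational map.

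By Theorem \ref{thm:debarre} and Proposition \ref{prop:irreducible}, the map $M(v_-)\times M(v_+)\to J$ is surjective with connected fibres. So $\pi$ is surjective. Let $M(v)\to J'\to J$ be its Stein factorization. As $J'\to J$ is finite, the rational map $M(v_-)\times M(v_+)\dashrightarrow J'$ is a morphism. It is surjective because $J'$ is irreducible. So $J'\to J$ is bijective.
\end{proof}

\section{The holonomy of the fibres}\label{sec:holonomy}

In this section $d\ge18$.

\subsection{Towers of extensions}
Call a primitive class \emph{basic} if its square is at most $5$. Split $v$ into its parents, and continue to split every non-basic class. We get a binary tree whose leaves $v_1,\dots,v_r$ are $\alpha\geq 1$ copies of $(2,1)$ and $\beta\geq 1$ copies of one of the classes $(1,0)$, $(1,1)$. Since $d\ge18$, we have $\alpha+\beta\ge3$. So $\sum e(v_i)\ge10$, and $\prod M(v_i)\to J$ is surjective. Choose a general point $(E_1,\dots,E_r)$ of the product. We may assume that:
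\begin{enumerate}[(a)]
\item $E_i$ is an isolated point of its fibre under $\pi$;
\item $\prod M(v_i)\to J$ is a submersion at this point, and $\sum\pi(E_i)$ is a regular value of $\pi\colon M(v)\to J$;
\item $\Ext^k(E_i,E_j)=0$ for $i\ne j$ and $k\ne1$.
\end{enumerate}
Only (c) needs proof. By Serre duality it amounts to $\Hom(E_i,E_j)=\Hom(E_i,\tau E_j)=0$, which is clear if $v_i=v_j$. If $v_i\ne v_j$, the cone of a non-zero map is stable by Lemma \ref{lem:triangle}. The object of class $(2,1)$ then has its invariant in $I(1,0)+I(1,1)$, which fails for a general object by Corollary \ref{cor:six}.

To each vertex $u$ of the tree we attach a variety $W_u$ and a family $\sE_u$, defining a morphism $f_u\colon W_u\to M(u)$. For a leaf $v_i$ we take a point and $E_i$. For $u=u_-+u_+$, condition (c) shows that $\sA=\Ext^1(\sE_{u_+},\sE_{u_-})$ is a vector bundle of rank $u_-\cdot u_+\ge2$ on $W_{u_-}\times W_{u_+}$. We let $W_u=\PP(\sA)$, with the universal extension
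\begin{equation}\label{eq:universal}
\sE_{u_-}\otimes\sO(1)\to\sE_u\to\sE_{u_+}.
\end{equation}
Its members are stable by Lemma \ref{lem:triangle}. Put $W=W_v$ and $f=f_v$. The variety $W$ is simply connected, and $f(W)$ lies in a smooth fibre $F$ of $\pi$. A general fibre arises in this way. We call the fibres of $W\to W_{v_-}\times W_{v_+}$ the \emph{top fibres}.

\begin{definition}
A smooth rational curve $L\subset W_u$ is \emph{standard} if, up to a twist, $\sE_u|_L$ is an extension
\[ A\boxtimes\sO_L(1)\to\sE_u|_L\to B\boxtimes\sO_L, \]
where $A$ and $B$ are iterated extensions of complementary non-empty sets of the leaves $E_i$ below $u$, and $\End A=\End B=\C$.
\end{definition}

\begin{lemma}\label{lem:lines}
The space $H_2(W_u)$ is spanned by standard curves of two kinds: lines in the fibres of $\PP(\sA)$, and sections over rational curves $\bar L\subset W_{u_-}\times W_{u_+}$ such that $\PP(\sA|_{\bar L})$ is a non-trivial bundle.
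\end{lemma}
\begin{proof}
Lines in the fibres are standard by \eqref{eq:universal}. By induction, it suffices to lift the standard curves of $W_{u_\pm}$.

Let $\bar L\subset W_{u_-}\times\{E_+\}$ be standard, with objects $A,B$. By (c), up to a twist,
\[ \sA|_{\bar L}\simeq\Ext^1(E_+,A)\otimes\sO(1)\ \oplus\ \Ext^1(E_+,B)\otimes\sO . \]
Both summands are non-zero, because all products $v_i\cdot v_j$ are positive. So the projective bundle is non-trivial. A non-zero element of $\Ext^1(E_+,A)$ defines a section over $\bar L$. This section is standard: $B$ is unchanged, and $A$ is replaced by the corresponding non-split extension, which has only scalar endomorphisms by (c). For $\bar L\subset\{E_-\}\times W_{u_+}$ one uses an element of $\Ext^1(B,E_-)$ in the same way.
\end{proof}

\begin{lemma}\label{lem:splitting}
For a standard curve $L\subset W$ there are $k\ge2$ and $N$ such that
\[ f^*T_{M(v)}|_L\simeq\sO(2)\oplus\sO(1)^{k-2}\oplus\sO^N\oplus\sO(-1)^k . \]
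The restriction of $f$ to a top fibre is an immersion, and the non-zero sections of its normal bundle vanish nowhere.
\end{lemma}
\begin{proof}
All $\Ext^2$ groups among $A$ and $B$ vanish, and so do $\Hom(A,B)$ and $\Hom(B,A)$. So $f^*T_{M(v)}|_L$ has a filtration whose graded pieces, starting from the subbundle, are
\[ \big(\Ext^1(B,A)\otimes\sO(1)\big)/\sO,\qquad\big(\Ext^1(A,A)\oplus\Ext^1(B,B)\big)\otimes\sO,\qquad\Ext^1(A,B)\otimes\sO(-1). \]
Here $\sO$ is embedded by the extension class, which vanishes nowhere. The first piece is $\sO(2)\oplus\sO(1)^{k-2}$, and the filtration splits for degree reasons. In particular $f|_L$ is non-constant, and its differential maps $T_L$ isomorphically onto $\sO(2)$.

So $f$ is an immersion on a top fibre $P$. The same filtration exists over $P$, and its first piece is the image of $T_P$. The normal bundle is thus an extension of $\sO(-1)^k$ by a trivial bundle, and all its sections lie in the trivial subbundle.
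\end{proof}

\subsection{The Beauville--Bogomolov decomposition}
The fibre $F$ is connected, and $K_F\equiv0$ by Proposition \ref{prop:K}. By \cite{Bea83}, it has a finite \'etale cover $\widetilde F$ which is a product of an abelian variety, irreducible symplectic manifolds, and simply connected Calabi--Yau manifolds of dimension at least $3$ with special unitary holonomy. Choose a lift $W\to\widetilde F$ of $f$.

\begin{lemma}\label{lem:onefactor}
We can write $\widetilde F=F_0\times G$, where $F_0$ is one of the Calabi--Yau factors and $W\to G$ is constant.
\end{lemma}
\begin{proof}
Let $L$ be a standard curve. Each factor in which $L$ is not contracted contributes a summand of degree at least $2$ to $f^*T_F|_L$. By Lemma \ref{lem:splitting} we have $h^0(f^*T_F|_L(-2))\le1$, so there is exactly one such factor.

Let $F_0$ be this factor for a line $L$ in a top fibre, and let $G$ be the product of the others. The line deforms together with the $E_i$, so by (b) the map from $H^0(f^*T_{M(v)}|_L)$ to the tangent space of $J$ is surjective. Hence $f^*T_F|_L$ is a direct summand of $f^*T_{M(v)}|_L$. The pullback of $T_{F_0}$ to $L$ therefore has a summand $\sO(2)$ and no summand $\sO(-2)$. It is not self-dual, so $F_0$ is neither abelian nor symplectic. All top fibres are contracted in $G$.

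Suppose $W\to G$ is non-constant. Then some section $L$ as in Lemma \ref{lem:lines} is not contracted in $G$, and so it is contracted in $F_0$. Consider the map $h\colon\PP(\sA|_{\bar L})\to F_0$. It is an immersion on each fibre $P$. Its derivative along $\bar L$ is a section of the normal bundle of $P$ in $F_0$, and vanishes at $L\cap P$. This bundle is a subbundle of the normal bundle in $M(v)$, so the section is zero by Lemma \ref{lem:splitting}. Thus $\ker dh$ is a line field transverse to the fibres. It trivializes $\PP(\sA|_{\bar L})$ over $\bar L\simeq\PP^1$, contradicting Lemma \ref{lem:lines}.
\end{proof}

Let $g_0\in G$ be the image of $W$.

\begin{lemma}\label{lem:rigid}
Let $u$ be a vertex of the tree and $U\subset G$ a Zariski neighbourhood of $g_0$. If a morphism $\psi\colon W_u\times U\to M(u)$ restricts to $f_u$ over $g_0$, then its image is $f_u(W_u)$.
\end{lemma}
\begin{proof}
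Let $u$ be a leaf. Then $\pi\circ\psi$ extends to a morphism $G\to J$. Since $G$ is the product of an abelian variety and a simply connected one, the image is a translate of an abelian subvariety. It lies in $I(u)\ne J$, and $J$ is simple, so it is a point. By (a), $\psi$ is constant.

Let $u=u_-+u_+$. We are free to shrink $U$. Decompose the family $\psi^*\sE$ using Orlov's semiorthogonal decomposition for the projective bundle $W_u\times U\to W_{u_-}\times W_{u_+}\times U$, with respect to $\sO,\sO(1),\dots$. The components commute with base change. Over $g_0$ they are $\sE_{u_+},\sE_{u_-},0,\dots,0$, by \eqref{eq:universal}. Vanishing and stability are open conditions, and $W_{u_-}\times W_{u_+}$ is proper. So, after shrinking $U$, there is a triangle
\[ \mathcal F_-\otimes\sO(1)\to\psi^*\sE\to\mathcal F_+ , \]
where $\mathcal F_\pm$ are families of stable objects. They define morphisms $\psi_\pm\colon W_{u_-}\times W_{u_+}\times U\to M(u_\pm)$. Over $g_0$, the map $\psi_\pm$ contracts the factor $W_{u_\mp}$, so by the rigidity lemma it does so everywhere. By induction its image is $f_{u_\pm}(W_{u_\pm})$. Every member of $\psi^*\sE$ is then a non-split extension of a member of $\sE_{u_+}$ by a member of $\sE_{u_-}$, and so lies in $f_u(W_u)$.
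\end{proof}

\begin{proposition}\label{prop:CY}
The fibre $F$ has trivial canonical bundle and holonomy $\SU(d-10)$. Its fundamental group is finite, and trivial for even $d$. The map $\pi$ is the Albanese map of $M(v)$.
\end{proposition}
\begin{proof}
Apply Lemma \ref{lem:rigid} to $W\times G\to F_0\times G\to M(v)$. The image has dimension $\dim f(W)+\dim G$, and it equals $f(W)$. So $G$ is a point and $F_0$ is the universal cover of $F$. In particular $H^i(F,\omega_F)=0$ for $0<i<d-10$.

By \cite[Theorem 2.1 and Proposition 7.6]{Kol86}, the sheaves $R^i\pi_*\omega_{M(v)}$ are torsion free, and $R^{d-10}\pi_*\omega_{M(v)}=\sO_J$. So they vanish for $0<i<d-10$. The Leray spectral sequence and Corollary \ref{cor:A} give $\chi(\pi_*\omega_{M(v)})=2^{10}$. Hence $\pi_*\omega_{M(v)}\ne0$, and $\omega_F$ has a section. It is therefore trivial, and the holonomy is $\SU(d-10)$. If $d$ is even, then $\chi(\sO_F)=2=\chi(\sO_{F_0})$, so $F=F_0$.

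The same spectral sequence gives $h^1(\sO_{M(v)})=h^9(\sO_J)=10$. As $\pi$ is surjective on $H_1(-,\Z)$, it is the Albanese map.
\end{proof}

\subsection{Proof of the main results}\label{ssec:main}

\begin{proof}[Proof of Theorems \ref{thm:A} and \ref{thm:B}]
For very general $X$, all statements except those on Kodaira dimensions are contained in Propositions \ref{prop:K}, \ref{prop:irreducible}, \ref{prop:eleven}, \ref{prop:surjective}, \ref{prop:CY} and Corollary \ref{cor:six}.

Consider the smooth projective family $\mathcal M$ of the spaces $M(v)$ over a Zariski open set of GM threefolds, with its proper map to the family $\mathcal J$ of intermediate Jacobians. The connectedness of $M(v)$, the equality $K_{M(v)}\equiv2\pi^*\theta$ and the map induced by $\pi$ on $H_1$ are topological. So is $e(v)$, which is the largest $e$ with $(\pi^*\theta)^e\ne0$. These facts therefore extend to every member of the family. For $d\ge14$ the general fibre of $\mathcal M\to\mathcal J$ is connected and $\mathcal J$ is smooth, so all fibres are connected. The fibres over regular values are deformation equivalent, so for $d\geq 18$ they all have the properties in Proposition \ref{prop:CY}. This proves Theorem \ref{thm:B}.

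The numerical dimension of $K_{M(v)}$ is $e(v)$, so $\kappa(M(v))\le e(v)$. Conversely, a numerically trivial twist of $K_{M(v)}$ is the pullback of an ample line bundle on $J$. Its Iitaka dimension is $e(v)$, and this is at most $\kappa(M(v))$ by \cite[Theorem 3.1]{CP11}. Finally, by adjunction, a general non-empty fibre of $\pi$ is smooth with numerically trivial canonical class. Its components have Kodaira dimension $0$.
\end{proof}

\end{document}
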